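\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\TT}{\mathcal T}
\newcommand{\sB}{\mathsf B}
\newcommand{\sK}{\mathsf K}
\newcommand{\sD}{\mathsf D}
\newcommand{\bg}{\mathbf g}
\newcommand{\bk}{\mathbf k}
\newcommand{\ba}{\mathbf a}
\newcommand{\bu}{\mathbf u}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
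\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Rates for Geodesic Push-Forwards]{Rates of Convergence for Geodesic Push-Forwards\\ of Horocycle and Circle Arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the push-forwards under the Teichm\"uller geodesic flow of a horocycle arc or a circle arc through any translation surface converge to the affine measure on its orbit closure, with no exceptional times and with a rate which is sharp up to constants. The rate is exponential exactly when the surface satisfies a Diophantine condition, and all surfaces with algebraic periods do. In particular, the count of periodic billiard bands in every rational triangle has a power-saving error term.
\end{abstract}
\maketitle

\section{Introduction}

The push-forwards of a horocycle arc, or of a circle arc, under the Teichm\"uller geodesic flow have long been expected to converge to an $\SL(2,\R)$-invariant measure. G.~Forni \cite{Fo2} deduced from the work of A.~Eskin, M.~Mirzakhani and A.~Mohammadi \cite{EM}, \cite{EMM} that they do once a set of times of zero density is discarded. Following a question of W.~Veech, he conjectured that no times need be discarded.

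The conjecture holds in some rank one loci by \cite{BSW} and \cite{CWY}, and J.~Chaika and O.~Khalil \cite{CK} obtained convergence along a set of full Banach density. In 2026 O.~Solan announced a solution. His note \cite{So} outlines the proof for horocycle invariant measures, which relies on a forthcoming theorem on simplicity of the Lyapunov spectrum. Exact quadratic asymptotics for cylinders follow from his announcement and from one by X.~Zhang \cite{Zh}, which we know only through \cite{Ay}. As far as we know these results are qualitative. Rates are known for almost every surface \cite{NRW} and in homogeneous settings such as those of \cite{St} and \cite{LMW}. Steps towards rates for individual points of moduli space were taken in \cite{Sa}, \cite{Rac} and \cite{Ta}.

In this paper we determine the speed of convergence, up to constants, for \emph{every} translation surface. Along the way we obtain a complete proof of the conjecture, independent of the announcements above.

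We follow the scheme of \cite{BFLM}, \cite{LMW} and \cite{BH}: produce a little dimension transverse to the orbits, raise it to almost full dimension, and finish with the spectral gap as in \cite{Ve}, \cite{Sa}. The main new ingredient is in the middle step. We smooth a measure by the Gaussian of the Hodge norm and average the $(1+\epsilon)$-th power of its $L^{1+\epsilon}$ norm over scales. The result turns out to be strictly superharmonic, on average, along Teichm\"uller discs. This was suggested by the contraction of negative Sobolev norms found by J.~DeWitt and D.~Dolgopyat \cite{DD}. Gaussian smoothing has also been used for self-similar measures, for instance in \cite{KK}.

In \S\ref{sec:walk} we introduce a random walk, and in \S\ref{sec:gauss} we prove the superharmonicity. We transfer it to moduli space in \S\ref{sec:exp}, obtain the initial dimension in \S\ref{sec:closing} and full dimension in \S\ref{sec:full}. The results below are derived in \S\ref{sec:limits} and \S\ref{sec:count}.

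\medskip
Write $G=\SL(2,\R)$ and
$$
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
h_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
r_\theta=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.
$$
Let $x$ be a point of a stratum of unit area Abelian differentials, with labelled zeros and marked points. Let $\M=\overline{Gx}$ and let $\mu=\mu_x$ be the affine probability measure on $\M$. Distances are taken in the metric of Avila, Gou\"ezel and Yoccoz \cite{AGY}, and $\|f\|_{\rm Lip}$ is the sum of the uniform norm and the Lipschitz constant. An \emph{arc at $x$} is the normalized Lebesgue measure $\nu$ on $\{h_sx: s\in I\}$ or on $\{r_\theta x:\theta\in I\}$, for a compact interval $I$. We set
$$
\disc_\nu(t):=\sup\{|(g_t)_*\nu(f)-\mu(f)| : \|f\|_{\rm Lip}\le 1\}.
$$
Convergence is delayed when $x$ is close to an orbit which is far from dense. Accordingly, let $\varrho_x(\varepsilon)$ be the largest $\varrho\le\varepsilon$ such that every $G$-orbit in $\M$ at distance less than $\varrho$ from $x$ is $\varepsilon$-dense in the unit ball of $\M$ about $x$. This number is positive, since $Gx$ is dense and the ball is compact.

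\begin{theorem}\label{thm:main}
For every $x$ and every arc $\nu$ at $x$ there are $C,\kappa>0$ such that, for $0<\varepsilon<1/2$,
$$
\disc_\nu(t)\le C\varepsilon^\kappa\qquad\text{for all } t\ge C\log\frac1{\varrho_x(\varepsilon)}\,.
$$
Conversely, if $t\ge0$ and $\disc_\nu(t)\le\varepsilon^C$, then $2t\ge\log(\varepsilon^C/\varrho_x(\varepsilon))$.
\end{theorem}

The constants come from compactness arguments, and we do not compute them. The first consequence is Conjecture 1.4 of \cite{Fo2}.

\begin{corollary}\label{cor:forni}
For every arc $\nu$ at $x$ we have $(g_t)_*\nu\to\mu_x$ as $t\to+\infty$. For every horocycle invariant probability measure $\nu$ we have $(g_t)_*\nu\to\int\mu_y\,d\nu(y)$, which is a single affine measure if $\nu$ is ergodic.
\end{corollary}

Call $x$ \emph{Diophantine} if $\varrho_x(\varepsilon)\ge\varepsilon^D$ for some $D$ and all $\varepsilon<1/2$.

\begin{theorem}\label{thm:exp}
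Let $\nu$ be an arc at $x$. Then $\disc_\nu(t)=O(e^{-\kappa t})$ for some $\kappa>0$ if and only if $x$ is Diophantine. This is so in each of the following cases:
\begin{enumerate}
\item the relative periods of $x$ are algebraic, up to the action of $\operatorname{GL}(2,\R)$;
\item the same holds for the absolute periods, and $\M$ has rank at least two;
\item the field of definition of $\M$ is not $\Q$.
\end{enumerate}
\end{theorem}

Some condition is needed. A double cover of the square torus branched over $(0,0)$ and $(\alpha,0)$, with $\alpha$ a Liouville number, is not Diophantine.

Let $N(x,L)$ be the number of cylinders on $x$ of circumference at most $L$. By the method of \cite{EMa} and \cite{NRW} we derive:

\begin{corollary}\label{cor:count}
For every $x$ we have $N(x,L)\sim c_\M L^2$, with $c_\M$ a Siegel--Veech constant. If $x$ is Diophantine, then for some $\kappa>0$
$$
N(x,L)=c_\M L^2+O(L^{2-\kappa}).
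$$
An estimate of the same form holds for the bands of periodic billiard trajectories in every rational polygon with algebraic side lengths, in particular in every rational triangle.
\end{corollary}

\section{A random walk on the orbit closure}\label{sec:walk}

In this section we recall some known results and derive a large deviation estimate. The surface $x$ is fixed from now on. The letters $C,c$ denote positive constants which may depend on $x$ and vary from line to line.

The norm of \cite{AGY} of a relative cohomology class $v$ is the supremum of $|v(s)|/|s|$ over saddle connections $s$. Closed balls for the associated distance are compact, every $g\in G$ is $\|g\|^2$-Lipschitz, and $\dist(y,gy)\le C\|g-1\|$ for $g$ near $1$.

Let $\M^\circ$ be the set of points where $\M$ does not cross itself and the automorphism group is the generic one. It is open, invariant, of full measure, and contains $x$. There $\M$ is modelled on the unit area locus of $\R^2\otimes\TT$, where $\TT$ is a flat subbundle of real relative cohomology. The kernel $R\subset\TT$ of the projection to absolute cohomology is a trivial bundle. The quotient $V=\TT/R$ is symplectic \cite{AEM} and invariant under the Hodge star \cite{Fi}, and $\frac12\dim V$ is the \emph{rank}. The field of definition $\KK$ of $\TT$ is a totally real number field, and the Galois conjugates $\TT^\iota$, $V^\iota$ are flat \cite{Wr}, \cite{Fi}.

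Let $\Pi_y\subset\TT_y$ be the tautological plane and $W_y\supset R$ its symplectic orthogonal. The normal bundle to the orbits is $E=\R^2\otimes W$. We put $d=\dim E=\dim\M-3$.

We use Theorem 1.2 of A.~Eskin, S.~Filip and A.~Wright \cite{EFW}. \emph{The algebraic hull of $\TT$ consists of all the maps which are the identity on $R$, are symplectic on $V$, and preserve $\Pi$. For a non-trivial conjugate $\TT^\iota$ the same is true without the last condition.} Measurable invariant subbundles of tensor bundles thus correspond to invariant subspaces of these groups. The hulls of $V^\iota$ and, in rank at least two, of $W/R$ are not compact. By the Kontsevich--Forni formula \cite{Fo1}, \cite{FMZ}, these bundles have a positive top Lyapunov exponent.

Let $K=\operatorname{SO}(2)$ and let $m$ be the normalized Haar measure on $\{g:\log\|g\|\le1\}$. It is symmetric and $K$-bi-invariant. We denote its Markov operator by $P$. Let $\bg_1,\bg_2,\dots$ be independent \emph{steps} of law $m$, let $\bg_0$ be independent of them with any $K$-bi-invariant law, and put
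$$
y_t=\bg_t\cdots\bg_1\bg_0\,x .
$$
Let $\V$ be a continuous normed equivariant bundle over $\M^\circ$ on which the steps act with bounded norm. We write $\lambda_+(\V)$ for the top exponent of the walk with respect to $\mu$, and $\lambda_-(\V)$ for the least value of $\lambda_+$ on a non-zero measurable invariant subbundle. For the standard representation both equal a number $\ell>0$. The exponents of the walk are $\ell$ times those of the geodesic flow (see \cite{CE}).

\begin{lemma}\label{lem:LD}
Let $\delta>0$ and let $\chi$ be bounded and continuous on $\M$. Let $v\in\V_{y_0}\setminus\{0\}$, with $(\bg_0,v)$ independent of the steps. With probability at least $1-Ce^{-cT}$,
$$
\Big|\frac1T\sum_{j<T}\chi(y_j)-\mu(\chi)\Big|\le\delta,\qquad
\lambda_-(\V)-\delta\le\frac1T\log\frac{|\bg_T\cdots\bg_1v|}{|v|}\le\lambda_+(\V)+\delta .
$$
The constants do not depend on the law of $(\bg_0,v)$.
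\end{lemma}

In particular the lemma applies uniformly to all time intervals $[t,t+T]$.

\begin{proof}
By \cite{EMM}, Propositions 2.13 and 2.16, there are countably many affine invariant submanifolds $\mathcal N\subsetneq\M$, the empty one included, and each has a Margulis function $f\ge1$. This function is $K$-invariant and finite off $\mathcal N$. Its sublevel sets have compact closures disjoint from $\mathcal N$, it changes by a bounded factor in one step, and its averages over large circles are at most $f/4+C$. Hence $f(y_j)$ has uniformly bounded expectation, and $P^nf\le f/2+b$ for some $n,b$.

For large $L$ we have $P^n(f+L)\le(1+b/L)(f+L)$ everywhere, and $P^n(f+L)\le\frac45(f+L)$ where $f>L$. We iterate along each residue class modulo $n$ and apply Markov's inequality. For every $\eta>0$ we find $L$ such that $f(y_j)\le L$ for all but $\eta T$ times $j<T$, up to probability $Ce^{-cT}$.

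Let $\hat y_j$ be the walk on the projective bundle started at $(y_0,[v])$, and put $\psi(y,[v])=\int\log(|gv|/|v|)\,dm(g)$. By Azuma's inequality, up to probability $Ce^{-cT}$, the logarithmic growth of $v$ is within $\eta T$ of $\sum_{j<T}\psi(\hat y_j)$. Likewise $|\sum_{j<T}(\varphi-P\varphi)(\hat y_j)|\le\eta T$ for any fixed bounded $\varphi$.

If the lemma failed, we could choose paths of lengths tending to infinity which violate it, but satisfy more and more conditions from a countable list of those above. Any limit of their empirical measures on $\M$ is a stationary probability measure giving no mass to any $\mathcal N$. Ergodic stationary measures are affine \cite{EM}, so the limit is $\mu$. Along a subsequence the empirical measures of $\hat y_j$ converge to a stationary lift $\hat\mu$ of $\mu$.

It remains to see that $\lambda_-\le\hat\mu(\psi)\le\lambda_+$, and we may assume $\hat\mu$ ergodic. By Birkhoff's theorem $\hat\mu$-almost every vector grows at the rate $\hat\mu(\psi)$, which gives the upper bound. As in \cite{FK}, the vectors which almost surely grow at most at this rate form a non-zero invariant subbundle, which gives the lower bound.
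\end{proof}

\section{Gaussian smoothing along Teichm\"uller discs}\label{sec:gauss}

In this section we prove our main estimate, which concerns only the linear cocycle. Until \S\ref{sec:limits} we assume $d>0$. Put $R'=R$ in rank at least two, and let $R'$ be any hyperplane of $R$ in rank one. Set
$$
E^1=\R^2\otimes R',\qquad E^0=E/E^1,\qquad d_j=\dim E^j .
$$
We norm these bundles using the Hodge norm on $W/R$ and fixed Euclidean norms on $\R^2$ and $R$. If $d_1=0$, integrals over the variable with index $1$ are omitted and $(0,d_1)$ means $\{0\}$.

Let $y\in\M^\circ$ and let $\sigma$ be a finite compactly supported measure on $E^0_y\oplus E^1_y$. For $0<\epsilon\le1$, $g\in G$ and $\bu=(u_0,u_1)$ put
$$
Z_g(\bu)=\int\sigma\{w':|g(w'-w)_j|\le e^{-u_j},\ j=0,1\}^{\epsilon}\,d\sigma(w).
$$

\begin{proposition}\label{prop:linear}
Let $g=\bg_T\cdots\bg_1$.
\begin{enumerate}
\item[(a)] We have $\EE\,Z_g(\bu)\le Ce^{C\epsilon^2T}Z_1(\bu)$, with $C$ depending only on $d$.
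\item[(b)] Suppose that the rank is at least two and let $J\subset(0,d_0)$ be compact. There are $\epsilon>0$ and a continuous function $\chi$ on $\M$, constant outside a compact set, with $\mu(\chi)>0$, such that
$$
\EE\Big[\exp\Big(\sum_{j<T}\chi(\bg_j\cdots\bg_1y)\Big)Z_g(\bu)\Big]\le C\int e^{\epsilon\,\ba\cdot(\bu'-\bu)}Z_1(\bu')\,d\bu'
$$
for all $y$, all $\ba\in J\times(0,d_1)$ and all $\sigma$ with bounded density.
\end{enumerate}
\end{proposition}

\subsection{The Hodge norm}
Transport the norm at $gy$ back to $E^0_y\oplus E^1_y$. This gives a norm $|\cdot|_z$ depending analytically on the point $z=Kg$ of the hyperbolic plane. Let $\Sigma(z)=\Sigma^0(z)\oplus\Sigma^1(z)$ be its inverse Gram matrix, whose determinant is constant. Put $A_i=(\partial_i\Sigma)\Sigma^{-1}$ for an orthonormal frame $\partial_1,\partial_2$. The period map is holomorphic, hence harmonic, and Siegel space is totally geodesic among positive matrices. The harmonic map equation $\operatorname{div}A=0$ passes to sums and tensor products, so
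\begin{equation}\label{eq:harm}
\Delta\Sigma=(A_1^2+A_2^2)\Sigma .
\end{equation}
We normalize the hyperbolic metric suitably. The variational formulas of \cite{Fo1} (see \cite{FMZ}, \S2) then give, in suitable orthonormal bases,
\begin{equation}\label{eq:A}
A_i=J_i\otimes1+1\otimes B_i,\qquad J_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad J_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}
Here $B_i=0$ on $R'$ and $R/R'$, while $B_i=\bigoplus_jb_jJ_i$ on $W/R$. The $b_j$ are the singular values of the second fundamental form, and $0\le b_j<1$ because the tautological plane has been removed. In particular $\|A_i\|\le2$, and \emph{$[A_1,A_2]$ is invertible}.

In rank at least two, call $y$ \emph{good} if no proper non-zero subspace of $E^0_y$ is invariant under all the $A_i(z)$. By analyticity it is the same to let $z$ range over any open set. For good $y$, the $b_j$ do not all vanish on an open dense set of $z$.

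\begin{lemma}\label{lem:good}
Almost every $y$ is good.
\end{lemma}

\begin{proof}
The commutants of the $A_i(z)$ form a measurable invariant subbundle of $\operatorname{End}(E^0)$. Its elements commute with $\Sigma(z)\Sigma(z')^{-1}$, so their norms do not depend on $z$. The hull $\SL(2,\R)\times\operatorname{Sp}(W/R)$ therefore acts on this subbundle through a compact group, hence trivially. By Schur's lemma it consists of scalars. If $L$ is invariant under all the $A_i(z)$, then its orthogonal complement $\Sigma(z)\operatorname{Ann}(L)$ at $z$ is $A_i(z)$-invariant, and so does not depend on $z$. The orthogonal projection onto $L$ is then in the commutant.
\end{proof}

Let $P_0,P_1$ be the projections onto $E^0_y,E^1_y$. The next lemma is in the spirit of the Darmois--Skitovich characterization of Gaussians.

\begin{lemma}\label{lem:rigid}
Let $y$ be good and let $\pi$ be a probability measure with $\int e^{|v|_{z_0}^2/4}d\pi<\infty$. For $(u,z)$ near $(0,z_0)$ put
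$$
p_\pi(u,z)=\int e^{(|v|_{z_0}^2-|v-u|_z^2)/2}d\pi(v),\qquad S_\pi(u,z)=-\Sigma(z)\nabla_u^2\log p_\pi .
$$
Suppose that $S_\pi(u,z)$ always commutes with $P_0$, $A_1(z)$ and $A_2(z)$. Then $\log p_\pi$ is quadratic in $u$, and $S_\pi(0,z_0)$ is the orthogonal projection onto a subspace $L^0\oplus(\R^2\otimes R'')$, where $L^0$ is $0$ or $E^0_y$ and $R''\subset R$.
\end{lemma}

\begin{proof}
At $z_0$, each $A_i$ can be moved from any slot of the symmetric tensor $\Theta=\nabla^3_u\log p_\pi$ to any other. Hence
$$
\Theta(A_1A_2v_1,v_2,v_3)=\Theta(v_1,A_1v_2,A_2v_3)=\Theta(A_2A_1v_1,v_2,v_3).
$$
As $[A_1,A_2]$ is invertible, $\Theta=0$. So $\pi$ is a Gaussian on a translate of a subspace $L$, and $e^{|v|_{z_0}^2/2}\pi$ has there a density $e^{-Q/2+\text{affine}}$ for a quadratic form $Q$ on $L$.

The self-adjoint operator $1-S_\pi$ is the covariance of a tilt of $\pi$, so its range is $L$. Thus $L$ is invariant under $P_0$ and all the $A_i(z)$, and $L^\perp$ has the stated form. On $L$ we have $1-S_\pi=(1+M)^{-1}$, where $M(z)$ represents $Q$ with respect to $|\cdot|_z$.

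Work on $L$, in local conformal coordinates. Then $\partial_iM=A_iM$ and $[A_i,M]=0$, and $\partial_2A_1-\partial_1A_2=-[A_1,A_2]$ commutes with $M$. Therefore
$$
0=\partial_2[A_1,M]-\partial_1[A_2,M]=2[A_1,A_2]M,
$$
and $M=0$.
\end{proof}

\subsection{The second variation}
Let $q=1+\epsilon$. Let $p_\Sigma$ be the convolution of $\sigma\ne0$ with the centred Gaussian density of covariance $\Sigma$, and let $F(\Sigma)=\int p_\Sigma^q$. For $\Sigma=1$ this is comparable to the sum of the $q$-th powers of the masses of the unit cubes. Consequently
\begin{equation}\label{eq:FZ}
F\big(e^{-2u_0}\Sigma^0(Kg)\oplus e^{-2u_1}\Sigma^1(Kg)\big)\asymp e^{\epsilon(d_0u_0+d_1u_1)}Z_g(\bu).
\end{equation}
We compute derivatives in linear coordinates in which $\Sigma=1$. Write $p=p_1=e^\phi$, $\xi=\nabla\phi$, $S=-\nabla^2\phi$, $\partial_A=\tr(A\nabla^2)$ and $\langle f\rangle=\int fp^q$. Let $\pi_w$ be the probability measure proportional to $e^{-|v|^2/2}\sigma(w+dv)$. The derivatives of $\phi$ at $w$ are the cumulants of $\pi_w$, except that $S=1-\Cov(\pi_w)$. By H\"older's inequality and $\|p_2\|_q\le\|p_1\|_q$,
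\begin{equation}\label{eq:moment}
\Big\langle\int e^{|v|^2/4}d\pi_w\Big\rangle=2^{d/2}\int p_1^\epsilon p_2\le2^{d/2}F .
\end{equation}
So $\langle|f|\rangle=O(F)$ for any fixed polynomial $f$ in the derivatives of $\phi$.

\begin{lemma}\label{lem:hess}
For commuting symmetric matrices $A,B$, let $F_{A,B}=\partial_s\partial_{s'}F(e^{sA+s'B})|_{s=s'=0}$. Then $dF(A)=-\frac\epsilon2\langle\tr AS\rangle$ and
$$
F_{A,B}=\frac\epsilon2\big\langle\tr(ASBS)-\tr(ABS)\big\rangle+\frac{\epsilon^2}4\big\langle\tr(AS)\tr(BS)+q^{-1}\partial_A\partial_B\phi\big\rangle .
$$
\end{lemma}

\begin{proof}
Put $a=\partial_A\phi$ and $b=\partial_B\phi$. By the heat equation, the derivative of $\phi$ in the direction $B$ is $\frac12(b+\xi\cdot B\xi)$. Integration by parts reads $\langle\operatorname{div}X\rangle=-q\langle\xi\cdot X\rangle$. Taking $X=B\xi$ gives $dF(B)=\frac\epsilon2\langle b\rangle$. The derivative of $\langle a\rangle$ in the direction $B$ is
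$$
\big\langle\tfrac q2a(b+\xi\cdot B\xi)+\tfrac12\partial_Ba+\tr(ASBS)+\xi\cdot B\nabla a\big\rangle .
$$
Taking $X=aB\xi$ and then $X=B\nabla a$ turns this into $\langle\tr(ASBS)+\frac\epsilon2ab+\frac\epsilon{2q}\partial_Ba\rangle$. Finally $F_{A,B}=d^2F(A,B)+dF(AB)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
After rescaling we may take $\bu=0$. By \eqref{eq:harm}, the Laplacian of $F(\Sigma(z))$ is $\sum_iF_{A_i,A_i}$. One step of the walk averages over a hyperbolic disc $\mathbb D$. So for smooth $\Phi$ we have Green's formula
\begin{equation}\label{eq:green}
P\Phi-\Phi=\int_{\mathbb D}\Delta\Phi\,\mathcal G\,dz,
\end{equation}
where the left side is evaluated at the centre, and $\mathcal G$ is integrable and positive inside $\mathbb D$. The functions $\Phi$ below satisfy $|\nabla\log\Phi|=O(\epsilon)$.

(a) Let $\Phi(\Sigma)=\int e^{-d\epsilon|s|}F(e^s\Sigma)\,ds$. Since $0\le\langle\tr S\rangle\le d\cdot F$, we have $|\partial_s\log F(e^s\Sigma)|\le d\epsilon/2$, and so $\Phi\asymp F/\epsilon$. As $\tr(ASAS)\le\tr(A^2S^2)$, Lemma \ref{lem:hess} gives $F_{A,A}\le F_{1,A^2}+C\epsilon^2F$. The term $F_{1,A^2}$ is the derivative in $s$ of $dF(A^2)=O(\epsilon F)$. Integration by parts in $s$ yields $\Delta\Phi\le C\epsilon^2\Phi$. Hence $P\Phi\le(1+C\epsilon^2)\Phi$, and (a) follows by iteration and \eqref{eq:FZ}.

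(b) Put $\beta_j=d_j-a_j$ and
$$
\Phi(\Sigma)=\int e^{-\epsilon(\beta_0u_0+\beta_1u_1)}F(e^{-2u_0}\Sigma^0\oplus e^{-2u_1}\Sigma^1)\,d\bu .
$$
This is finite, since $0<a_j<d_j$ and $\sigma$ has bounded density and compact support. By \eqref{eq:FZ} it suffices to prove $P\Phi\le e^{-\chi(y)}\Phi$ for all $y$.

The integrand of $\Phi(\Sigma(z))$, divided by $\Phi$, is a probability density in $(\bu,w)$. Let $\EE_z$, $\Cov$, $\Var$ refer to it, and put $X_j=\tr(P_jS)$. Multiplying $\Sigma^j$ by $e^s$ multiplies $\Phi$ by $e^{-\epsilon\beta_js/2}$. Differentiating this identity gives
\begin{equation}\label{eq:homog}
\EE_zX_j=\beta_j,\qquad \Phi_{D,B}/\Phi-\frac{\epsilon^2}4\,\EE_z\tr(DS)\,\EE_z\tr(BS)=0
\end{equation}
whenever $D$ is scalar on each block and $B$ is block diagonal.

Let $A_i^j$ be the blocks of $A_i$, and define $\vartheta\ge1$ by $\sum_i\tr(A_i^0)^2=2d_0\vartheta^2$. Then $\vartheta>1$ unless all the $b_j$ vanish. Take $D=\vartheta P_0+P_1$ and $B=D^{-1}(A_1^2+A_2^2)$. In terms of the blocks of $S$ and the Hilbert--Schmidt norm,
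\begin{align*}
\mathcal Q_z(S)&:=\tr(DSBS)-\sum_i\tr(A_iSA_iS)\\
&=\sum_i\Big(\tfrac12\|[A^0_i,S_{00}]\|^2+\tfrac12\|[A_i^1,S_{11}]\|^2+\vartheta^{-1}\|A_i^0S_{01}-\vartheta S_{01}A_i^1\|^2\Big).
\end{align*}
If $\vartheta>1$, the last sum of squares vanishes only for $S_{01}=0$. Otherwise, project $S_{01}$ non-trivially to one of the blocks of \eqref{eq:A}, with parameter $b$. Comparing the eigenvalues of $A_1$ gives $\vartheta=1+b$, and comparing those of $[A_1,A_2]$ gives $\vartheta^2\le1+b^2$, which is absurd. Hence there is a continuous function $\eta$ on $\M^\circ$, with values in $[0,1]$ and positive where $\vartheta>1$, such that $\eta\|S_{01}\|^2\le\mathcal Q_z(S)/2$.

From $\Delta\Phi/\Phi$ we subtract the second identity of \eqref{eq:homog} for $(D,B)$, and we add $\eta$ times that for $(P_0,P_1)$. Lemma \ref{lem:hess} gives
\begin{equation}\label{eq:key}
\frac{\Delta\Phi}\Phi\le-\frac\epsilon4\,\EE_z\mathcal Q_z(S)+\frac{\epsilon^2}4\,\mathcal R_z,
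\end{equation}
where
$$
\mathcal R_z=\sum_i\EE_z(\tr A_iS)^2-\Cov(\tr DS,\tr BS)+\eta\Cov(X_0,X_1)+C\,\EE_z|\nabla^4\phi| .
$$
By \eqref{eq:moment}, $\mathcal R_z$ is bounded. So $P\Phi\le(1+C\epsilon^2)\Phi$ everywhere.

We claim that, for all sequences $\epsilon\to0$, with base points tending to a good point $y$ and with arbitrary $\sigma$ and $\ba$,
\begin{equation}\label{eq:claim}
\limsup\epsilon^{-2}\Big(\frac{P\Phi}\Phi-1\Big)\le-2\chi_0(y),\qquad\chi_0(y):=\frac1{16}\min_{a\in J}a(d_0-a)\int_{\mathbb D}\eta\,\mathcal G\,dz>0 .
\end{equation}
By \eqref{eq:green} and \eqref{eq:key} we need only consider sequences along which $\int\EE_z\mathcal Q_z(S)\,\mathcal G\,dz\to0$. Fix $z_0$ inside $\mathbb D$. Under $\EE_{z_0}$ we view $\pi=\pi_w$ as a random measure, after undoing the scaling by $\bu$. By \eqref{eq:moment} its laws are tight and its cumulants are uniformly integrable to any power. For $(u,z)$ near $(0,z_0)$, translation of $w$ by $u$ gives
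$$
\EE_z\mathcal Q_z(S)=\frac{\Phi(z_0)}{\Phi(z)}\,\EE_{z_0}\big[p_\pi(u,z)^q\,\mathcal Q_z(S_\pi(u,z))\big].
$$
The functions $p_\pi>0$ and $S_\pi$ are continuous on each compact set $\{\pi:\int e^{|v|^2/4}d\pi\le L\}$. We integrate in $(u,z)$ and pass to a limit law. Almost every $\pi$ for that law has $\mathcal Q_z(S_\pi(u,z))=0$ near $(0,z_0)$. As $\vartheta>1$ on a dense set, Lemma \ref{lem:rigid} applies.

In the limit we thus have $\nabla^4\phi=0$, $\tr A_iS=0$, $X_0\in\{0,d_0\}$ and $\tr BS=2\tr DS=2(\vartheta X_0+X_1)$. So $\mathcal R_{z_0}$ tends to
$$
-2\Var(\vartheta X_0+X_1)+\eta\Cov(X_0,X_1)\le-\frac\eta2\Var X_0=-\frac\eta2\,a_0(d_0-a_0).
$$
The inequality comes from completing the square in $X_1$, and the equality from \eqref{eq:homog}. Fatou's lemma now gives \eqref{eq:claim}.

Take a compact set of good points of measure close to $1$. By \eqref{eq:claim}, for small $\epsilon$ we have $P\Phi\le(1-\epsilon^2\chi_0)\Phi$ on a neighbourhood of it. Let $\psi$ be a cutoff equal to $1$ on the compact set and compactly supported in that neighbourhood. Then $\chi=\epsilon^2(\psi\chi_0-C(1-\psi))$ has the required properties.
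\end{proof}

\section{Local exponents}\label{sec:exp}

In this section we apply Proposition \ref{prop:linear} to the distribution of the walk. For a finite measure $\sigma$ on $\R^d$, of mass $|\sigma|$, and a symmetric convex body $\sK$, we consider the density $\sD_\sigma(\sK)=\sigma(w+\sK)/\vol\sK$ as a function of $w$.

\begin{lemma}\label{lem:dens}
Let $L\ge1$.
\begin{enumerate}
\item[(a)] If $\sK\subset\sK'$, then $\sD_{\sigma'}(\sK')\le L\,\sD_\sigma(\sK)$ off a set of $\sigma$-measure $C|\sigma'|/L$.
\item[(b)] $\sD_\sigma(\sK_1)\sD_\sigma(\sK_2)\le L^3\,\sD_\sigma(\sK_1\cap\sK_2)\sD_\sigma(\sK_1+\sK_2)$ off a set of $\sigma$-measure $C|\sigma|/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The body $\sK'$ is covered by $C\vol\sK'/\vol\sK$ translates of $\sK/2$, and $1/\sigma(w+\sK)$ has integral at most $1$ over each such translate. So (a) follows from Fubini's theorem and Markov's inequality.

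For (b), John's theorem gives linear coordinates in which $\sK_1,\sK_2$ are comparable to smaller coordinate boxes with dyadic sides. Let $Q_1,Q_2$ be the atoms containing $w$ of the corresponding dyadic partitions, and $Q_3$ that of their finest common coarsening. As in (a), we may replace $\sigma(w+\sK_i)$ by $L\sigma(Q_i)$. It remains to note that $\sigma(Q_1)\sigma(Q_2)/\sigma(Q_1\cap Q_2)\sigma(Q_3)$ has integral at most $|\sigma|$, and that the same ratio of volumes is $1$.
\end{proof}

\subsection{Coordinates}
For small $w\in E_x$, let $x\dotplus w$ be the unit area surface with periods proportional to $x+w$. The map $(b,w)\mapsto b(x\dotplus w)$, for $b\in G$ near $1$, is a chart $\U'\Subset\M^\circ$. Here $w$ is the usual coordinate of $\Pi_y$ in the Grassmannian of $\TT_x$, and $w\bmod E^1$ is that of its image in $\TT_x/R'$. We trivialize flat bundles over $\U'$, identify $E_x$ with $E^0\oplus E^1$ by an orthogonal splitting, and fix a small product neighbourhood $\U\Subset\U'$ of $x$.

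Let $g$ be a product of $T\ge1$ steps, with $y,gy\in\U$. Parallel transport gives a monodromy matrix $\gamma(g,y)$. The Galois conjugates of this matrix and of its inverse have norm at most $e^{CT}$. As $g^{\pm1}$ is $e^{2T}$-Lipschitz, the $e^{-CT}$-balls about $y$ and $gy$ are mapped by $g$ and $g^{-1}$ into $\U'$, with constant monodromy. There $g$ acts on $w$ by the fractional linear map defined by $\gamma$. This map and its inverse descend to $E^0$, and their first two derivatives are at most $e^{CT}$. Its derivative $A(g,y)$ is the cocycle $E_y\to E_{gy}$, up to bounded identifications preserving $E^1$.

A time $t$ is a \emph{visit} if $y_t\in\U$, and then $w_t$ is the $w$-coordinate of $y_t$. Let $\nu_t$ be the law of $y_t$ restricted to $\U$, and let $\sigma_t$ be its image under $w$. Let $N$ be a large parameter. For $\bk=(k_0,k_1)$ with $k_0\ge k_1\ge0$, let $\sB_\bk$ be the product of the balls of radii $e^{-k_jN}$ in $E^j$. The \emph{local exponent} at a visit is
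$$
H_t(\bk)=-\frac1N\log\sigma_t(w_t+\sB_\bk)\ge0 .
$$
It is non-decreasing in $k_0$ and $k_1$.

An event is \emph{negligible} if its probability is at most $Ce^{-cN}$. The constants may depend on fixed parameters such as $\bk$ or $\delta$, but not on $N$, $R'$, the law of $\bg_0$, or the times involved. All times will lie in $[1,N^2]$, so that we may take unions over them. We write $X\preceq Y$ if $\{X>e^{\delta N}Y\}$ is negligible for every $\delta>0$. Statements about visits are meant on the event that the times in question are visits. By Lemma \ref{lem:LD}, off a negligible event every interval of length $\delta N$ contains a visit.

Let $\bar\nu_t=db\otimes\sigma_t$ on $\U$, where $db$ is Haar measure. \emph{To prove that an event determined by $y_t$ and later steps is negligible, we may replace $\nu_t$ by $\bar\nu_t$.} Indeed, one step from any point has bounded density along the orbit and reaches boundedly many plaques of $\U$. So $\nu_t\le db\otimes\tilde\sigma$ for a measure $\tilde\sigma$ of bounded mass. The set where $d\sigma_t/d\tilde\sigma<e^{-\delta N}$ has $\sigma_t$-measure at most $Ce^{-\delta N}$, and elsewhere $\nu_t\le e^{\delta N}\bar\nu_t$.

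\subsection{Evolution of the exponents}
In what follows $t<t'$ are visits, $T=t'-t\le2sN$ and $g=\bg_{t'}\cdots\bg_{t+1}$. We denote by $C_1$ a sufficiently large constant.

\begin{lemma}\label{lem:transport}
If $C_1s\le k_1$, then
$$
\sigma_{t'}(w_{t'}+\sB_\bk)\preceq\sigma_t\big(w_t+2A(g,y_t)^{-1}\sB_\bk\big).
$$
In rank one the same holds for any $s$ on the event $\|g\|\le e^{(k_1-\delta)N}$, for any $\delta>0$.
\end{lemma}

\begin{proof}
Let $a=3k_0$. Partition $\U$ into products of a cube of side $e^{-aN}$ in $b$ and a box in $w$, the boxes being comparable to $\sB_\bk$ with difference set contained in it. Let $Q$ be the atom of $y_{t'}$. We claim that
\begin{equation}\label{eq:three}
e^{-3aN}\sigma_{t'}(w_{t'}+\sB_\bk)\preceq\nu_{t'}(Q)\preceq\bar\nu_t(g^{-1}Q)\le Ce^{-3aN}\sigma_t(w_t+2A^{-1}\sB_\bk).
\end{equation}
First, $\sigma_{t'}(w_{t'}+\sB_\bk)/\nu_{t'}(Q)$ has expectation $O(e^{3aN})$. Second, for fixed $g$, the preimages of the atoms with $\bar\nu_t(g^{-1}Q)\le e^{-\delta N}\nu_{t'}(Q)$ have total $\bar\nu_t$-mass at most $e^{-\delta N}$.

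For the third inequality, $g^{-1}$ maps the plaques of $Q$ into distinct plaques and preserves their Haar measure. It sends $w_{t'}+v$ to $w_t+A^{-1}(v+v')$. By Taylor's formula, in $E_x$ and in its quotient $E^0$, we have $|v'|\le e^{CT}|v|^2$ and $|P_0v'|\le e^{CT}|P_0v|^2$. So $v'\in\sB_\bk$ if $v\in\sB_\bk$.

In rank one, moving $w$ is a translation of relative periods, and $G$ normalizes these translations. So the action on $w$ is affine, and $A=(b'^{-1}gb)\otimes1$, where $b,b'$ are the coordinates of $y_t,y_{t'}$. The bound on $\|g\|$ ensures that $g^{-1}Q\subset\U'$.
\end{proof}

Divide $\U$ into cubic \emph{cells} of side $e^{-k_1N/2}$, and mark a point in each. Let $y'$ be the marked point of the cell of $y_t$. For $C_1s\le k_1$ we put
$$
\sK_\bk=A(g,y')^{-1}\sB_\bk,
$$
which agrees with $A(g,y_t)^{-1}\sB_\bk$ up to a factor $2$. Write $\sD(\sK)$ for $\sD_{\sigma_t}(\sK)$ evaluated at $w_t$. The inequalities of Lemma \ref{lem:dens} hold for $\sD$, in the sense of $\preceq$, for random bodies which are smaller than a cell and depend only on the cell of $y_t$ and on later steps. To see this, pass to $\bar\nu_t$, fix $b$ and the steps, apply the lemma on each enlarged cell, and sum. In particular
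\begin{equation}\label{eq:transport}
\sigma_{t'}(w_{t'}+\sB_\bk)\preceq\sigma_t(w_t+\sK_\bk).
\end{equation}

\begin{lemma}\label{lem:gain}
Let $C_1s\le\min(k_1,k_0-k_1)$.
\begin{enumerate}
\item[(a)] We have $\sigma_t(w_t+\sK_\bk)\preceq\sigma_t(w_t+\sB_\bk)$.
\item[(b)] Suppose that the rank is at least two, that $J\subset(0,d_0)$ is compact, and that $T\ge sN$. There are $C_0$ and $c=c(J)>0$ with the following property. Let $\ba\in J\times(0,d_1)$ and $\alpha\in\R$. Off a negligible event, if
$$
H_t(\bk')\ge\alpha+\ba\cdot(\bk'-\bk)\quad\text{whenever }|\bk'-\bk|_\infty\le C_0s,
$$
then $H_{t'}(\bk)\ge\alpha+cs$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $A(g,y')$ is block triangular. Since $k_0-k_1\ge C_1s$, deleting its off-diagonal block changes $\sK_\bk$ by a bounded factor. So $\sK_\bk$ is comparable to the body defining $Z_g(N\bk)$ at the point $y'$. We pass to $\bar\nu_t$ and work in one cell.

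(a) Let $\sigma$ be the restriction of $\sigma_t$ to the points of the cell where $H_t(\bk)\ge\alpha$. Then $Z_1(N\bk)\le C|\sigma|e^{-\epsilon\alpha N}$. By Proposition \ref{prop:linear}(a), the pairs $(g,w)$ with $\sigma(w+\sK_\bk)>e^{-(\alpha-\delta)N}$ have measure at most $C|\sigma|e^{C\epsilon^2T-\epsilon\delta N}$. For small $\epsilon$ the sum over the cells is negligible. By Lemma \ref{lem:dens}(a) we may replace $\sigma(w+\sK_\bk)$ by $\sigma_t(w+\sK_\bk)$. We conclude by letting $\alpha$ run over a $\delta$-net of $[0,dk_0+1]$, since larger values of $H_t(\bk)$ are negligible.

(b) Let $\bk^\pm=\bk\pm C_0s(1,1)$, with $C_0$ so large that $\sB_{\bk^+}\subset\sK_\bk\subset\sB_{\bk^-}$. Subdivide the cell into boxes comparable to $\sB_{\bk^-}$. Let $\sigma$ be the restriction of $\sigma_t$ to the points of one box where the hypothesis holds. Convolve it with the uniform probability measure on $\sB_{\bk^+}$. This changes by a bounded factor both $Z_g(N\bk)$ and the $Z_1(N\bk')$ for $\bk'$ between $\bk^-$ and $\bk^+$. In this window
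$$
e^{\epsilon N\ba\cdot(\bk'-\bk)}Z_1(N\bk')\le C|\sigma|e^{-\epsilon\alpha N}.
$$
Up to constants, $Z_1$ is unchanged when $k'_j$ decreases below $k_j^-$, and decays like $e^{-\epsilon d_jNk'_j}$ when $k_j'$ increases above $k^+_j$. Hence the integral in Proposition \ref{prop:linear}(b) is $O(N^2|\sigma|e^{-\epsilon\alpha N})$.

Arguing as in (a), we get $\sigma_t(w_t+\sK_\bk)\preceq e^{-\alpha N-X/\epsilon}$, where $X$ is the sum of $\chi$ along the path of $y'$. This path stays exponentially close to that of $y_t$, and $\chi$ is uniformly continuous. So $X\ge\mu(\chi)T/2$ off a negligible event, by Lemma \ref{lem:LD}. Now use \eqref{eq:transport}.
\end{proof}

We can chain \eqref{eq:transport} and part (a) along boundedly many visits. For visits $t<t'\le t+O(N)$ and every $\delta>0$ we obtain
\begin{equation}\label{eq:mono}
H_{t'}(\bk)\ge H_t(\bk)-\delta\qquad\text{off a negligible event.}
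\end{equation}
By Lemma \ref{lem:dens}(a), increasing $k_j$ by $u$ increases $H_t$ by at most $d_ju+\delta$ off a negligible event. So \eqref{eq:mono} also holds for $k_1=0$ and for $k_1=k_0$.

Lemma \ref{lem:LD} was not used in Lemmas \ref{lem:transport} and \ref{lem:gain}(a). These therefore hold, with uniform constants, for the walk started at any point of $\M^\circ$.

\section{Separation of orbits}\label{sec:closing}

In this section we prove that the exponents $H_t(k,0)$ become large. Our use of Galois conjugates is modelled on the finiteness theorems of \cite{EFW}.

We define a flat bundle $\V$ over $\KK$, an invariant subbundle $\mathcal B$ and an equivariant section $\xi$ of $\mathcal B$.
\begin{itemize}
\item In rank at least two, $\V\cong\Lambda_0^2V$ consists of the traceless endomorphisms of $V$ which are self-adjoint for the symplectic form. The vector $\xi_y$ is the traceless part of the symplectic projection onto the image of $\Pi_y$, and $\mathcal B_y=\R\xi_y$.
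\item In rank one, $\V=\TT^*$ and $\mathcal B_y=\operatorname{Ann}(\Pi_y)\cong R^*$. The vector $\xi_y$ corresponds to a unit covector with kernel $R'$.
\end{itemize}
In both cases the cocycle is trivial on $\mathcal B$, and on $\U'$ the section $\xi$ is a Lipschitz function of $w\bmod E^1$. Cohomology with coefficients in the integers of $\KK$ defines the \emph{integral} vectors $\zeta$ of $\V$. We let $\|\zeta\|$ be the largest norm of a Galois conjugate of $\zeta$.

If $\KK\ne\Q$, we fix a non-trivial embedding $\iota$ and put $\V^+=\V^\iota$ and $\zeta^+=\iota\zeta$. If $\KK=\Q$, we let $\iota$ be the identity and let $\zeta^+$ be the component of $\zeta$ in the invariant complement $\V^+$ of $\mathcal B$. This complement is $E^0\oplus\Lambda_0^2(W/R)$ in rank at least two and $V^*$ in rank one. In all cases the description of the hull gives
$$
\lambda_-(\V^+)>0 .
$$
Indeed $\V^+$ is a sum of irreducible bundles with positive top exponent, unless it is $(\TT^\iota)^*$. In that case every non-zero invariant subbundle contains $(V^\iota)^*$.

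For $Y\ge2$, let $\omega(Y)$ be the minimum of $1/Y$ and of $|\zeta^+|$ over non-zero integral $\zeta\in\V_x$ with $\|\zeta\|\le Y$.

\begin{lemma}\label{lem:omega}
We have $\omega(Y)\ge c\,\varrho_x(Y^{-C})$. In the three cases of Theorem \ref{thm:exp} we have $\omega(Y)\ge Y^{-C}$.
\end{lemma}

\begin{proof}
If $\KK\ne\Q$, both assertions hold because non-zero algebraic integers have norm at least $1$. Let $\KK=\Q$ and $0<\|\zeta\|\le Y$, and suppose that $u=|\zeta^+|\le Y^{-C}$ with $C$ large. We claim that $\zeta\in\mathcal B_{x'}$ for some $x'$ with $\dist(x,x')\le Cu$.

In rank one, $\zeta|_R$ is non-zero and integral, and we solve the linear equation $\zeta(x+w)=0$. In higher rank, $\zeta=a\xi_x+O(u)$ with $|a|\ge c$. As $\xi_x$ satisfies a quadratic equation, $1\wedge\zeta\wedge\zeta^2=O(Y^2u)$. This tensor has bounded denominators, so it vanishes. Thus $\zeta/a$ has exactly two eigenvalues, and one of its spectral projections is $O(u)$-close to the projection defining $\xi_x$. Its range is the image of $\Pi_{x'}$ for a suitable $x'$, which proves the claim.

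For every $y\in Gx'\cap\U$, the space $\mathcal B_y$ now contains a non-zero integral vector of norm $O(Y)$. Each such vector confines $w$ to a proper affine subspace. So $Gx'\cap\U$ lies in at most $Y^C$ hyperplanes of the chart, and $Gx'$ is not $Y^{-C'}$-dense near $x$. Hence $Cu\ge\varrho_x(Y^{-C'})$.

In particular $\zeta^+$ never vanishes. In cases (1) and (2) the linear map $\zeta\mapsto\zeta^+$ has algebraic coefficients, and Liouville's inequality gives $\omega(Y)\ge Y^{-C}$.
\end{proof}

We now specify $\bg_0$. Given $t_*>0$, let it be the product of the steps of an independent walk, stopped when the logarithm of the norm first exceeds $t_*$. Its law is $K$-bi-invariant and $t_*\le\log\|\bg_0\|\le t_*+1$. We call $t_*$ \emph{$\tau$-late} if
$$
t_*\ge\tau\log\big(1/\omega(e^{\tau N})\big).
$$

\begin{lemma}\label{lem:avoid}
There is $C_2$ with the following property. Let $\tau_1\ge1$ and $Y=e^{\tau_1N}$, and let $t_*$ be $\tau$-late with $\tau$ large in terms of $\tau_1$. Off a negligible event, at a visit $t$ every integral $\zeta\in\V_{y_t}$ with $0<\|\zeta\|\le Y$ satisfies $|\zeta^+|\ge Y^{-C_2}$.
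\end{lemma}

\begin{proof}
We may assume $\KK=\Q$. Let $x_0=x,x_1,\dots$ be the whole walk, including the part which defines $\bg_0$. Let $u_j$ be the logarithm of the norm of the product of its first $j$ steps. Then $y_t=x_j$ with $j\ge t_*$ and $|u_j-t_*|\le2N^2$. Transport an offending $\zeta$ backwards along the path. Its component in $\mathcal B$ is constant. So at a visit where $|\zeta^+|\le1$ it belongs to a fixed list of $Y^C$ integral vectors, of norm at most $Y^2$.

Suppose that $|\zeta^+|\le1$ at time $0$. By lateness $|\zeta^+|\ge e^{-j/\tau}$ at that time. Lemma \ref{lem:LD} bounds the probability by $Y^C\sum_{j\ge t_*}e^{-cj}$, which is negligible since $t_*\ge\tau^2N$.

Otherwise there are consecutive visits $i<i'\le j$ with $|\zeta^+|>1$ at $i$ and $|\zeta^+|\le1$ at $i'$. Then $T:=j-i\ge cC_2\log Y$. Fix a small $\delta$. Either $i'-i>\delta T$, or the component $\zeta^+$ of a listed vector grows by at most $e^{C\delta T}$ between the times $i'\le i+\delta T$ and $i+T$. For any $K$-bi-invariant law at time $i$, this has probability at most $TY^Ce^{-cT}$, by Lemma \ref{lem:LD}.

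It remains to sum over $i$, knowing that $|u_i-t_*|\le2N^2+T$. The laws of the products at the times $i$, restricted to this condition, add up to a $K$-bi-invariant measure of mass $O(N^2+T)$. Indeed, the logarithm of the length of the image of a fixed unit vector is a random walk on $\R$ with drift $\ell$. Given $u_i$, it is within $1$ of $u_i$ with probability at least $1/2$. The sum over $T$ is therefore negligible when $C_2$ is large.
\end{proof}

\begin{proposition}\label{prop:closing}
For every $M$ there are $\tau,k$ such that, if $t_*$ is $\tau$-late and $t\ge\tau N$ is a visit, then $H_t(k,0)\ge M$ off a negligible event.
\end{proposition}

\begin{proof}
Let $n=\dim\V$. We choose $\Lambda$ large, and then $k$ and $\tau$ large. Off a negligible event there is a visit $t_0$ with $\Lambda^nN\le t-t_0\le2\Lambda^nN$. Fix $t_0$. By Lemma \ref{lem:dens}(a) it suffices to treat the exponents of the conditional laws given $y_{t_0}$. In this proof $\nu_j$ and $H_j$ refer to these laws, while probabilities remain unconditional. Lemmas \ref{lem:transport}, \ref{lem:gain}(a) and inequality \eqref{eq:mono} still apply. Put $\bk=(k,1)$ and $\xi=\xi_{y_{t_0}}$.

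\emph{Step 1: an integral vector.} For $0\le i\le n$, consider the monodromy matrices $\gamma$ whose conjugates have norm at most $e^{C\Lambda^iN}$ and which satisfy $|\gamma\xi-\xi|\le e^{-kN/2}$. Let $L_i\subset\V$ be their common fixed space. If $L_n=0$, some $n$ rows of the matrices $\gamma-1$ have a non-zero determinant. It lies in $\KK$ with bounded denominator, so it is at least $e^{-C'\Lambda^nN}$ in absolute value. For large $k$, Cramer's rule then contradicts $|\xi|\asymp1$.

Hence $L_0\supset\dots\supset L_n\ne0$, and $L_i=L_{i+1}$ for some $i$. Cramer's rule gives a non-zero integral $\zeta\in L_{i+1}$ with $\|\zeta\|\le e^{C'\Lambda^iN}$. Both $i$ and $\zeta$ depend only on $y_{t_0}$.

Let $\zeta_j$ be the transport of $\zeta$ to time $j$. Suppose that two paths from $y_{t_0}$, of length at most $\Lambda^{i+1}N$, end in the same atom $Q$ of the proof of Lemma \ref{lem:transport}. Their monodromies send $\xi$ to vectors at distance $O(e^{-kN})$, so the quotient of the monodromies fixes $\zeta$. Thus in this range of times \emph{$\zeta_j$ is a function $\zeta_Q$ of the atom of $y_j$.}

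\emph{Step 2: growth.} By Lemmas \ref{lem:avoid} and \ref{lem:LD}, off a negligible event $|\zeta_j^+|\ge\|\zeta\|$ throughout the range
\begin{equation}\label{eq:range}
C_3\Lambda^iN\le j-t_0\le\Lambda^{i+1}N,
\end{equation}
where $C_3$ does not depend on $\Lambda$. At visits this inequality implies $|\iota\zeta_j|\asymp|\zeta_j^+|$.

\emph{Step 3: gain.} Fix a small $s$. Let $j<j'$ be visits in the range \eqref{eq:range} with $sN\le T=j'-j\le2sN$. Let $g$ be the product of the steps between them, and $Q$ the atom of $y_{j'}$. Let $G_Q$ be the set of products $g'$ of $T$ steps such that, for some $y\in Q$,
$$
g'^{-1}y\in\U\quad\text{and}\quad|\iota(\gamma(g'^{-1},y)\zeta_Q)|\le|\iota\zeta_Q| .
$$
By Step 2 and Lemma \ref{lem:LD}, $g\in G_Q$ off a negligible event.

On the other hand $G_Q$ is small. Suppose that $|\zeta_{j'}^+|\ge\|\zeta\|$, and that the inverse of the product of the $T$ steps \emph{following} $j'$ lies in $G_Q$. Then $|\zeta^+_{j'+T}|\le C|\zeta_{j'}^+|$. By Lemma \ref{lem:LD} this has probability $O(e^{-2c_0T})$, with $c_0$ depending only on $x$. As $m$ is symmetric, Markov's inequality gives $m^{*T}(G_Q)\le e^{-c_0T}$ off a negligible event.

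Consider the event
$$
g\in G_Q,\qquad m^{*T}(G_Q)\le e^{-c_0T},\qquad\bar\nu_j(g^{-1}Q)\le e^{c_0T/2}\nu_{j'}(Q).
$$
Summing over atoms, we see that its measure for $\bar\nu_j\otimes m^{*T}$ is at most $e^{-c_0T/2}$. So the middle inequality of \eqref{eq:three} improves by the factor $e^{-c_0T/2}$. With Lemma \ref{lem:gain}(a) this gives $H_{j'}(\bk)\ge H_j(\bk)+c_0T/3N$ off a negligible event.

We chain these inequalities across \eqref{eq:range} and then use \eqref{eq:mono}. We obtain $H_t(k,1)\ge c_0(\Lambda-C_3-1)/4$. Since $H_t(k,0)\ge H_t(k,1)-d-1$ off a negligible event, it suffices to take $\Lambda$ large.
\end{proof}

\section{Full dimension}\label{sec:full}

In this section we prove the following.

\begin{proposition}\label{prop:full}
For every $\eta>0$ there is $\tau$ such that, if $t_*$ is $\tau$-late, then off a negligible event $H_t(1,1)\ge d-\eta$ at all visits $t\in[\tau N,2\tau N]$.
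\end{proposition}

Suppose that this fails for some $\eta$. Restrict the parameters in the estimates of \S\S\ref{sec:exp}--\ref{sec:full} to rational values, so that there is a countable list of negligible events. For each $j$ the proposition fails with $\tau=j$. Using \eqref{eq:mono}, we find $N_j\ge j$, a $j$-late $t_*$, and a single path with $H_t(1,1)\le d-\eta/2$ at all visits $t\le jN_j$. We can arrange that each listed event is avoided by these paths for all large $j$.

For rational $\tau>0$, take the exponents at the first visit after $\tau N_j$, which occurs at time $(\tau+o(1))N_j$. Along a subsequence they converge, locally uniformly in $\bk$, to a function $H^\tau(\bk)$. By \eqref{eq:mono} it increases with $\tau$, and we put $H=\lim_{\tau\to\infty}H^\tau$. This limit is locally uniform too. We have $H(0,0)=0$, and $H$ is non-decreasing and $d_j$-Lipschitz in $k_j$. By construction $H(1,1)<d$. We shall reach a contradiction by proving that $H(k,k)=dk$.

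\subsection{Rank at least two}
Lemma \ref{lem:gain}(b) passes to the limit, and by continuity to real parameters. For $k_0>k_1>0$, $\ba\in J\times[0,d_1]$ and small $s$, it gives
$$
H(\bk)\ge\min_{|\bk'-\bk|_\infty\le C_0s}\{H(\bk')-\ba\cdot(\bk'-\bk)\}+cs .
$$
Therefore $H-\psi$ has no interior local minimum if $\psi$ is smooth with $0<\partial\psi/\partial k_0<d_0$. At such a minimum we would have $0\le\partial\psi/\partial k_1\le d_1$, and we could take $\ba=\nabla\psi$ and let $s\to0$.

Fix $k_1>0$, and suppose that $H(\cdot,k_1)$ has mean slope less than $d_0$ on $[p,p']$, with $p>k_1$. By Proposition \ref{prop:closing} it is unbounded, so it has positive mean slope on some $[p',p'']$. Choose $\psi(k_0)$ with $0<\psi'<d_0$, with a larger mean slope on the first interval and a smaller one on the second. Then $H(\cdot,k_1)-\psi$ is smaller at $p'$ than at $p$ and $p''$. For large $L$, the function $H(k_0,k_1')-\psi(k_0)+L(k_1'-k_1)^2$ has an interior local minimum, which is impossible. So the slope in $k_0$ is always $d_0$, and
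\begin{equation}\label{eq:absfull}
H(2k,k)=H(k,k)+d_0k .
\end{equation}

It remains to fill the relative directions. By the description of the hull, every non-zero invariant subbundle of $E^*$ contains $(E^0)^*$. Hence
$$
\lambda_-(E^*)=\lambda_+(E^*)=\lambda:=\ell+\lambda_+(W/R)>\ell .
$$
Let $C_1s\le k$ and $sN\le T\le2sN$. Put $\sK=\sK_{(k,k)}$ and $\sK'=\sK_{(2k,k)}$. Let $\sB^-,\sB^+$ be the balls of radii $e^{-kN+\ell T}$ and $e^{-kN+\lambda T}$.

\begin{lemma}\label{lem:rel}
For every $\delta>0$ the following event is negligible:
$$
\sD(\sK')\le e^{\delta N}\sD(\sK)\quad\text{and}\quad\sD(\sB^-)>e^{(d+1)\delta N}\sD(\sB^+).
$$
\end{lemma}

\begin{proof}
Take $d$ conditionally independent continuations of the walk from $y_t$, with bodies $\sK_i\supset\sK_i'$. By Jensen's inequality it suffices to show that the occurrence of the event for all of them is negligible. We ignore dilations by $e^{\delta'N}$ with $\delta'$ arbitrarily small, since by Lemma \ref{lem:dens}(a) they change densities by at most $e^{C\delta'N}$.

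With this convention, Lemma \ref{lem:LD} for $\R^2$ and $E^*$ gives $\sK'_i\subset\sB^-$ and $\sK_i\subset\sB^+$. It also shows that a covector chosen independently of the $i$-th continuation has the same supremum on $\sK_i$ as on $\sB^+$. Choose $v_i\in\sK_i$ successively, maximizing a unit covector which vanishes on $v_1,\dots,v_{i-1}$. The determinant of these vectors is as large as their lengths allow. Hence $\sB^+\subset\sK_1+\dots+\sK_d$.

Let $\mathsf T_i=\sB^-+\sK_1+\dots+\sK_i$. As $\sK_i'\subset\mathsf T_{i-1}\cap\sK_i$, both parts of Lemma \ref{lem:dens} give
$$
\sD(\mathsf T_{i-1})\sD(\sK_i)\preceq\sD(\sK_i')\sD(\mathsf T_i).
$$
On our event it follows that $\sD(\sB^-)\preceq e^{d\delta N}\sD(\mathsf T_d)\preceq e^{d\delta N}\sD(\sB^+)$.
\end{proof}

We apply \eqref{eq:transport} to $\sK$ and Lemma \ref{lem:gain}(a) to $\sK'$. Since $\det A\asymp1$,
$$
\sD(\sK')\preceq e^{N(H_{t'}(k,k)+d_0k-H_t(2k,k))}\,\sD(\sK).
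$$
By \eqref{eq:absfull} the quantity in parentheses vanishes in the limit. So Lemma \ref{lem:rel} shows that $k\mapsto H(k,k)$ has slope $d$ on $[k-\lambda u,k-\ell u]$, for all $k>0$ and all small $u$. Thus $H(k,k)=dk$.

\subsection{Rank one}
Here $E=R\oplus R$. Let $n=\dim R$ and $\operatorname{pr}_\theta(u,v)=u\cos\theta+v\sin\theta$. An \emph{$r$-slab} is a set $\{(u,v):|(\varphi(u),\varphi(v))-a|\le r\}$, with $a\in\R^2$ and $\varphi$ a unit covector on $R$. The following projection theorem uses the Fourier method of R.~Kaufman \cite{Ka}. The measure $d\theta$ is normalized.

\begin{lemma}\label{lem:proj}
For $\eta,c\in(0,1]$ there is $\kappa>0$ such that the following holds for small $\rho$ and $0\le\alpha\le n-\eta$. Let $r=\rho^{\eta/4n}$. Let $\sigma$ be a measure of mass at most $1$ on the unit ball, which gives mass at most $\rho^{2\alpha}$ to $\rho$-balls and at most $r^c$ to $r$-slabs. Put
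$$
S_\theta=\big\{w:\sigma\{w':|\operatorname{pr}_\theta(w'-w)|\le\rho\}\ge\rho^{\alpha+\kappa}\big\}.
$$
Then $\int\sigma(S_\theta)\,d\theta\le\rho^\kappa$.
\end{lemma}

\begin{proof}
Suppose not, and write $X\lessapprox Y$ for $X\le\rho^{-C\kappa}Y$. The set $\operatorname{pr}_\theta S_\theta$ is covered by $O(\rho^{-\alpha-\kappa})$ balls of radius $\rho$. By H\"older's inequality, the mean of $\sigma(S_{\theta_1}\cap S_{\theta_2}\cap S_\theta)$ is at least $\rho^{3\kappa}$. Discard the triples in which two directions are $\rho^{4\kappa}$-close, and fix $\theta_1,\theta_2$ for which the integral over the remaining set $\Theta$ of angles $\theta$ is at least $\rho^{3\kappa}/2$. Let $S$ consist of the points of $S_{\theta_1}\cap S_{\theta_2}$ lying in $S_\theta$ for a set of $\theta\in\Theta$ of measure at least $\rho^{4\kappa}$. Then
\begin{equation}\label{eq:S}
\int_\Theta\sigma(S\cap S_\theta)\,d\theta\ge\rho^{4\kappa}.
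\end{equation}
Take $u=\operatorname{pr}_{\theta_1}w$ and $v=\operatorname{pr}_{\theta_2}w$ as coordinates. For $\theta\in\Theta$ we have $\operatorname{pr}_\theta w=a(u+sv)$, where $|a|^{\pm1}$, $|s|^{\pm1}$ and $|d\theta/ds|$ are $\lessapprox1$. Let $\varsigma$ be the image of $\sigma|_S$ under $v$.

We first claim that every strip $Y=\{|\varphi(v)-b|\le r\}$, with $\varphi$ a unit covector, satisfies
\begin{equation}\label{eq:strip}
\varsigma(Y)\lessapprox r^{c/2}.
\end{equation}
Fix $\theta\in\Theta$, and cut $S\cap S_\theta\cap\{v\in Y\}$ into pieces on which $\varphi(u)$ lies in an interval of length $r$. By the slab condition their masses satisfy $m_i\lessapprox r^c$. Let $n_i,n_i'$ be the $\rho$-covering numbers of their images under $\operatorname{pr}_{\theta_1}$ and $\operatorname{pr}_\theta$. Then $m_i\lessapprox\rho^{2\alpha}n_in_i'$. The images under $\operatorname{pr}_\theta$ overlap with multiplicity $\lessapprox1$, since $\varphi(v)$ is almost constant. So $\sum n_i$ and $\sum n'_i$ are $\lessapprox\rho^{-\alpha}$. By Cauchy--Schwarz $\sum\sqrt{m_i}\lessapprox1$, whence $\sum m_i\lessapprox r^{c/2}$. Integration over $\Theta$ gives \eqref{eq:strip}.

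Let $\mathsf A$ and $\mathsf A_\theta$ be the $\rho^{1-C\kappa}$-neighbourhoods of $\operatorname{pr}_{\theta_1}S$ and $a^{-1}\operatorname{pr}_\theta S_\theta$. Their volumes are $\lessapprox\rho^{n-\alpha}$. For a $\rho$-cube $I\subset R$ and any $v_0\in I$,
$$
\sigma(S\cap S_\theta\cap\{v\in I\})\lessapprox\rho^{2\alpha-n}\vol(\mathsf A\cap(\mathsf A_\theta-sv_0)).
$$
The cubes with $\varsigma(I)\le\rho^{\alpha+6\kappa}$ contribute $O(\rho^{5\kappa})$ to \eqref{eq:S}. On each of the others we average over $v_0$ with respect to $\varsigma$, and then we sum. With $\varsigma_s$ the dilate of $\varsigma$ by $s$, we get $\rho^{n-\alpha}\lessapprox\int_\Theta\langle1_{\mathsf A}*\varsigma_s,1_{\mathsf A_\theta}\rangle\,d\theta$. By Cauchy--Schwarz and Plancherel,
$$
\rho^{n-\alpha}\lessapprox\int|\hat1_{\mathsf A}(\xi)|^2\int_{|s|\lessapprox1}|\hat\varsigma(s\xi)|^2\,ds\,d\xi .
$$
The frequencies $|\xi|\le r^{-2}$ contribute $\lessapprox r^{-2n}(\vol\mathsf A)^2\lessapprox\rho^{n-\alpha+\eta/2}$. For the others, \eqref{eq:strip} shows that the inner integral is
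$$
\lessapprox\iint\min(1,|\xi\cdot(v-v')|^{-1})\,d\varsigma\,d\varsigma\lessapprox r^{c/2}.
$$
Thus $1\lessapprox\rho^{\eta/2}+r^{c/2}$, which is false for small $\kappa$.
\end{proof}

We use Proposition \ref{prop:closing} with $M=1$, $R'=\ker\varphi$, and a parameter $N'$ in place of $N$. If a slab of width $e^{-kN'}/2$ has $\sigma_t$-mass above $e^{-N'}$, it is contained in the exceptional event. So for some $c>0$, and all small $r$,
$$
\sigma_t(\text{any $r$-slab})\le r^c,
$$
provided that $t$ and $t_*$ satisfy the hypotheses of the proposition for $N'\asymp\log(1/r)$. For $r=e^{-uN_j}$ with $u$ fixed, they do along our sequence when $\tau$ and then $j$ are large. The exponent $c$ depends on neither $u$ nor $\tau$.

Let $2\alpha^*=\inf_kH(k,k)/k$, so that $\alpha^*<n$. Let $\kappa$ be given by Lemma \ref{lem:proj} for $\eta=\min(1,n-\alpha^*)$. Choose a rational $\alpha\ge0$ with $\alpha>\alpha^*-\kappa$, and either $\alpha<\alpha^*$ or $\alpha=0$. Fix $k>0$ and put $\rho=e^{-2kN}$. We apply the lemma to a constant multiple of the restriction $\sigma$ of $\sigma_t$ to the set $\{H_t(2k,2k)\ge4\alpha k\}$. For large $\tau$ this set contains the point of our path.

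Let $|\ell T/N-(k-2\delta)|\le\delta/2$. Off a negligible event $e^{(k-3\delta)N}\le\|g\|\le e^{(k-\delta)N}$, so Lemma \ref{lem:transport} applies. Moreover
$$
2A^{-1}\sB_{(k,k)}\subset\{|\operatorname{pr}_\theta|\le Ce^{3\delta N}\rho\}
$$
for a direction $\theta$ which, given $y_t$, has bounded density by the $K$-invariance of $g$. We combine Lemma \ref{lem:proj} with Lemma \ref{lem:dens}(a) for the projections of $\sigma$ and $\sigma_t$. Off a negligible event, $H_t(2k,2k)\ge4\alpha k$ implies $H_{t'}(k,k)\ge2(\alpha+\kappa)k-C\delta$. In the limit $H(k,k)\ge2(\alpha+\kappa)k$ for all $k$, against the definition of $\alpha^*$. This completes the proof of Proposition \ref{prop:full}. \qed

\section{Limits of geodesic push-forwards}\label{sec:limits}

In this section we prove Theorems \ref{thm:main} and \ref{thm:exp} and Corollary \ref{cor:forni}. If $d=0$, Proposition \ref{prop:full} is trivial and we put $\omega(Y)=1/Y$.

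\begin{proposition}\label{prop:rate}
For every arc $\nu$ at $x$ there are $C,\kappa>0$ such that $\disc_\nu(t)\le CY^{-\kappa}$ whenever $Y\ge2$ and $t\ge C\log(1/\omega(Y))$.
\end{proposition}

\begin{proof}
Let $\|f\|_{\rm Lip}\le1$ and $\mu(f)=0$. The representation of $G$ on $L^2_0(\mu)$ has a spectral gap \cite{AG}, and $f$ is Lipschitz along $K$. So $|\langle f\circ g,f\rangle|\le C\|g\|^{-\kappa_0}$ for some $\kappa_0\in(0,1)$, by \cite{Rat}. Put
$$
\Psi(y)=\int_0^1f(g_Th_sy)\,ds .
$$
Then $\|\Psi\|_{L^2}^2\le Ce^{-\kappa_0T}$ and $\Psi$ is $Ce^{2T}$-Lipschitz. For $b\in G$ near $1$ we also have
\begin{equation}\label{eq:Psi}
|\Psi(by)-\Psi(y)|\le C\|b-1\| .
\end{equation}
Indeed $h_sb=b_sh_{s'}$, with $b_s$ lower triangular and with both $b_s$ and $s\mapsto s'$ within $O(\|b-1\|)$ of the identity, the latter in $C^1$. Conjugation by $g_T$ does not expand $b_s$.

Let $\tau$ be given by Proposition \ref{prop:full} for $\eta=\kappa_0/100$. We may assume $Y$ large. With a small fixed $\delta$, set
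$$
N=\lfloor\tau^{-1}\log Y\rfloor,\qquad n=\lceil(\tau+\delta)N\rceil,\qquad t_*=t-\ell n-N/15 .
$$
If the constant in the hypothesis is large, $t_*$ is $\tau$-late.

Let $S$ be any set whose $e^{-N/2}$-neighbourhood in $\M$ has measure at most $e^{-2\eta N}$. We claim that $y_n\in S$ with probability at most $Ce^{-c_1N}$, uniformly in $S$. Off a negligible event there is a visit $j\in[\tau N,n]$ with $H_j(1,1)\ge d-\eta$. Fix $j$ and the product $g$ of the remaining steps, which is $Ce^{2\delta N}$-Lipschitz. As $\mu$ is invariant, $g^{-1}S$ meets $O(e^{(d+3-2\eta)N})$ cubes of side $e^{-N}$ in $\U$. In each, the points with $H_j(1,1)\ge d-\eta$ have $\bar\nu_j$-mass $O(e^{-(d+3-\eta)N})$. This proves the claim.

Let $\beta=\min(\eta,c_1/4)$. The product $\bg_n\cdots\bg_0$ has the law of $r_\psi g_ur_\theta$, with $\psi,u,\theta$ independent and the angles uniform. We have $u=t_*+\ell n+o(N)$ in probability, uniformly in $t_*$. So there is $u_0=t_*+\ell n+o(N)$ such that $|u-u_0|\le e^{-\beta N}$ with probability at least $ce^{-\beta N}/N$. Put $T=t-u_0$, which lies in $[N/20,N/10]$.

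By the $L^2$ and Lipschitz bounds, the claim applies to $S=\{|\Psi|>e^{-\beta N}\}$. We restrict to $|\psi|,|u-u_0|\le e^{-\beta N}$ and use \eqref{eq:Psi}. It follows that $|\Psi(g_{u_0}r_\theta x)|\le Ce^{-\beta N}$ outside a set of angles of measure $CNe^{(2\beta-c_1)N}$. Hence
$$
\int_0^{2\pi}|\Psi(g_{u_0}r_\theta x)|\,d\theta\le Ce^{-\beta N}.
$$
We have $g_Th_sg_{u_0}=g_th_{se^{-2u_0}}$, and $h_s=b(s)r_{\arctan s}$ with $b(s)=1+O(s)$ lower triangular. Therefore, uniformly over intervals $I\subset[0,2\pi]$,
$$
\int_If(g_tr_\theta x)\,d\theta=\int_I\Psi(g_{u_0}r_\theta x)\,d\theta+O(e^{-2u_0})=O(Y^{-\kappa})
$$
for some $\kappa>0$. This settles circle arcs.

For a horocycle arc we use $h_s=b(s)r_{\arctan s}$ again. The matrix $g_tb(s)g_{-t}$ is within $O(e^{-2t})$ of the diagonal part of $b(s)$. Cut the arc into pieces of length $Y^{-\kappa/2}$, and on each replace this diagonal part and $ds/d\theta$ by constants. The estimate for circle arcs then gives a total error $O(Y^{-\kappa/2})$.
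\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion follows from Proposition \ref{prop:rate} and Lemma \ref{lem:omega}, with $Y$ a small power of $1/\varepsilon$.

For the converse, suppose that $Gx'\subset\M$ misses the $\varepsilon$-ball about a point $y\in\M$ with $\dist(x,y)\le1$. Let $f=\max(0,\varepsilon-\dist(\cdot,y))$. Then $\mu(f)\ge c\varepsilon^{d+4}$. As $f$ vanishes on $Gx'$, we have $(g_t)_*\nu(f)\le C'e^{2t}\dist(x,x')$. For large $C$, the inequality $\disc_\nu(t)\le\varepsilon^C$ thus forces $\dist(x,x')\ge\varepsilon^Ce^{-2t}$. Hence $\varrho_x(\varepsilon)\ge\varepsilon^Ce^{-2t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
The equivalence follows from the two halves of Theorem \ref{thm:main}. In the three listed cases the rate is exponential by Proposition \ref{prop:rate} and Lemma \ref{lem:omega}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:forni}]
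For arcs, let $\varepsilon\to0$ in Theorem \ref{thm:main}. A horocycle invariant measure is the average of the unit horocycle arcs at its points, so dominated convergence applies. The map $y\mapsto\mu_y$ is invariant and takes countably many values. It is therefore almost everywhere constant if $\nu$ is ergodic.
\end{proof}

\section{Counting cylinders}\label{sec:count}

In this section we prove Corollary \ref{cor:count}. The only new point is that Siegel--Veech transforms are discontinuous across orbits.

Let $\nu$ be the full circle at $x$. For a function $\varphi$ on the disc of radius $2$, let $\hat\varphi(y)$ be the sum of $\varphi$ over the holonomies of the oriented cylinders of $y$. Let $n(y)$ be the number of these holonomies in the disc. The Siegel--Veech formula reads $\mu(\hat\varphi)=c_{\rm SV}\int\varphi$. By \cite{EMa}, Theorems 5.1 and 5.2, we have $n\le C\sys^{-5/4}$, where $\sys$ is the length of the shortest saddle connection, and the integrals of $\sys^{-3/2}$ against $(g_t)_*\nu$ are bounded. The integral against $\mu$ is then finite too.

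Let $\mathcal W_\rho\subset\M$ be the set of surfaces with a cylinder of circumference at most $2$ and area at most $\rho$.

\begin{lemma}\label{lem:wall}
The $\rho$-neighbourhood $S$ of $\mathcal W_\rho$ satisfies $\mu(S)\le C\rho^c$.
\end{lemma}

\begin{proof}
Let $j=\lfloor\delta\log(1/\rho)\rfloor$, with $\delta$ small. By the spectral gap,
$$
\mu(S)\mu(\U)\le\int\mu(gS\cap\U)\,dm^{*j}(g)+e^{-cj}.
$$
A point $y\in gS\cap\U$ is $\rho^{1-2\delta}$-close to a point of $\U'$ having a cylinder of area at most $\rho$ and circumference at most $2\rho^{-\delta}$. Its core curve and a saddle connection crossing it are integral relative cycles of norm $O(\rho^{-\delta})$. The determinant of their periods is a non-zero quadratic form on $\R^2\otimes\TT$, whose absolute value at $y$ is at most $\rho^{1/2}$. There are at most $\rho^{-C\delta}$ such forms. Their coefficients lie in $\KK$ and have height at most $\rho^{-C\delta}$, so each form has norm at least $\rho^{C\delta}$. Hence $\mu(gS\cap\U)\le\rho^{1/4-C\delta}$.
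\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
Let $0\le\varphi\le1$ be $\rho^{-1}$-Lipschitz and supported in the disc of radius $2$. In the sum $\hat\varphi$, weight each cylinder by $\min(1,\text{area}/\rho)$. Then multiply by a Lipschitz cutoff which vanishes for $\sys\le\rho$ and equals $1$ for $\sys\ge2\rho$. Call the result $f$.

Along a path in the stratum, a cylinder appears or disappears only with area zero. Locally its area is a minimum of determinants of the periods of its core curve and of crossing saddle connections. These can be taken no longer than the height plus the circumference. So the area of a cylinder of bounded circumference has a bounded local Lipschitz constant. It follows that $\|f\|_{\rm Lip}\le\rho^{-C}$.

On $\M$ we have $|\hat\varphi-f|\le n$, and $\hat\varphi=f$ outside $\mathcal W_\rho\cup\{\sys\le2\rho\}$. By Lemma \ref{lem:wall} this set has measure $O(\rho^c+\rho^{-1}\disc_\nu(t))$ for both $\mu$ and $(g_t)_*\nu$. Take for $\rho$ a small power of $\disc_\nu(t)+e^{-t}$. H\"older's inequality gives
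$$
(g_t)_*\nu(\hat\varphi)=c_{\rm SV}\int\varphi+O(\rho^c).
$$
By approximation from above and below, the same holds for the indicator $\varphi$ of the triangle $\{|v_1|\le v_2\le1\}$, which has area $1$.

For this $\varphi$ and $v\ne0$, the integral $\int_0^{2\pi}\varphi(g_tr_\theta v)\,d\theta$ is at most $2\arctan e^{-2t}$. Equality holds for $|v|\le e^t$, and the integral vanishes for $|v|>e^t\sqrt{1+e^{-4t}}$. Summing over oriented cylinders, we find
$$
2N(x,e^t)\le\pi e^{2t}\big(c_{\rm SV}+O(\rho^c)\big)\le2N\big(x,e^t\sqrt{1+e^{-4t}}\big).
$$
Both asymptotic formulas now follow from Theorems \ref{thm:main} and \ref{thm:exp}.

Finally, the number of periodic bands in a rational polygon is, up to a bounded error, a fixed multiple of the number of cylinders on its unfolding, with the vertices marked. The unfolding has algebraic periods, after a rotation, if the side lengths are algebraic. By the law of sines every rational triangle is similar to one with algebraic sides.
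\end{proof}

\end{document}
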